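\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\F}{{\mathcal F}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\R}{{\mathbb R}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Large central values]{Large central values of quadratic Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that $L(\frac12,\chi_d)$ is as large as
$\exp\big((1+o(1))\sqrt{\log X\log\log\log X/\log\log X}\big)$ for some fundamental discriminant $d$ between $X$ and $2X$. This bound was previously known under the Generalized Riemann Hypothesis. The proof treats the central values as the entries of a positive definite matrix, and it also gives values of the same strength for Rankin--Selberg $L$-functions.
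\end{abstract}

\maketitle

\section{Introduction}

Let $d$ be a fundamental discriminant, let $\chi_d$ be the associated primitive quadratic character, and let
$$
L(s,\chi_d)=\sum_{n=1}^{\infty}\chi_d(n)n^{-s}
$$
be its Dirichlet $L$-function. The question studied here is how large the central value $L(\frac12,\chi_d)$ can be when $d$ has size $X$. We write $\log_j$ for the $j$-fold iterated logarithm, and put
$$
\Phi(X)=\sqrt{\frac{\log X\,\log_3X}{\log_2X}}.
$$

Soundararajan \cite{So} showed by his resonance method that
\begin{equation}\label{1.1}
\max_{X<|d|\le 2X}L(\tfrac12,\chi_d)\ge\exp\Big(\Big(\frac1{\sqrt5}+o(1)\Big)\sqrt{\frac{\log X}{\log_2X}}\Big),
\end{equation}
and he obtained values of the same shape for $\zeta(\frac12+it)$. Building on work of Aistleitner \cite{Ai}, Bondarenko and Seip \cite{BS} later found that $|\zeta(\frac12+it)|$ exceeds $\exp(c\Phi(T))$ for some $t\le T$. De la Bret\`eche and Tenenbaum \cite{BT} showed that any $c<\sqrt2$ is admissible, and they also treated the family of all characters to a prime modulus. These improvements use a ``long'' resonator, supported on integers larger than any power of the conductor. The resulting off-diagonal terms cannot be estimated, and they are discarded because they are positive.

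For quadratic characters the off-diagonal terms are character sums to enormous moduli, and they have no definite sign. Darbar and Maiti \cite{DM} bounded them by assuming the Generalized Riemann Hypothesis (GRH), and replaced the right side of \eqref{1.1} by $\exp((\frac12+o(1))\Phi(X))$. Still under GRH, Dong, Wang, Zhang and Zhao \cite{DW1} raised the constant to $1$. In such arguments a sum over $d$ is bounded by $X^{1/2+\epsilon}$, and the length of the $L$-function costs a further factor $X^{1/4}$. The zero-free half-plane $\operatorname{Re}s>\frac78$ announced in \cite{OA} is therefore too weak to be simply substituted for GRH. Large values at bounded height on the critical line are studied in the recent preprint \cite{DW2}. At the central point itself, so far as we know, the order of the exponent in \eqref{1.1} has not been improved unconditionally. We obtain the full strength of the conditional bound, with no hypothesis on zeros and no appeal to \cite{OA}.

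\begin{thm}\label{thm1}
(a) Let $0<c<1$ and $\epsilon>0$ be given, and let $X$ be large. There are at least $X^{1-c^2/3-\epsilon}$ fundamental discriminants $X<d\le 2X$ with $L(\frac12,\chi_d)\ge\exp(c\Phi(X))$. In particular,
$$
\max_{X<d\le2X}L(\tfrac12,\chi_d)\ge\exp\big((1+o(1))\Phi(X)\big).
$$

(b) Let $0<\delta<\frac12$ be given, and let $D$ be large. Every set of at least $D^{\frac12+\delta}$ primes in $[D,2D]$ contains two distinct primes $q\equiv q'\pmod4$ with
$$
L(\tfrac12,\chi_{qq'})\ge\exp\big((2\sqrt\delta+o(1))\Phi(D)\big).
$$

(c) For each $0<c<\sqrt2$ there is a constant $T$ such that, for all large $X$,
$$
\max_{X<d\le2X}\ \max_{|t|\le T}|L(\tfrac12+it,\chi_d)|\ge\exp(c\Phi(X)).
$$
\end{thm}

The primes in part (b) need not be well distributed in any sense. One consequence is that, for fixed $\frac{61}{80}<\theta\le1$, every interval $[X,X+X^\theta]$ with $X$ large contains a fundamental discriminant $d$ with
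\begin{equation}\label{1.2}
L(\tfrac12,\chi_d)\ge\exp\big((\sqrt{4\theta-3}+o(1))\Phi(X)\big).
\end{equation}
The true maximum is expected to be larger still, of the form $\exp(C\sqrt{\log X\log_2X})$; see \cite{FGH}.

The proof rests on the observation that the matrix $(\chi_{qq'}(n))_{q,q'}$ is positive definite for every $n$, however large. Away from the central point there are precedents for obtaining large values in this spirit. Granville and Soundararajan \cite[Theorem 5b]{GS} used the pigeonhole principle to find large values of $L(1,\chi_d)$. Lamzouri \cite{La} recently used an ``almost-positivity'' property to treat characters of fixed order unconditionally, at any fixed point of $(\frac12,1]$. Darbar, Kerr, Munsch and Shparlinski \cite{DKMS} found large values on ratio sets of characters to a single modulus, a setting related to part (b).

At the central point two further things are needed. The first is an approximate functional equation whose weights are also positive definite in $(q,q')$. The second is a resonator for which no upper bound on the mean square is required, since we have no such bound. The device of bounding the resonance ratio directly by positivity goes back to Aistleitner, Mahatab and Munsch \cite{AMM}. To make it efficient enough, we use the polynomials behind the linear programming bound for spherical codes \cite{DGS, KL}, in the spectral form of that method \cite{BN, NS}. The sizes of the parameters are those of Bondarenko and Seip.

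The argument does not use the fact that characters form a group, and so it applies in higher degree. Let $H_k$ denote the set of normalized Hecke eigen-cusp forms of weight $k$ for ${\rm SL}_2({\mathbb Z})$.

\begin{thm}\label{thm2}
For every large even $k$ there are distinct forms $f,g\in H_k$ with
$$
L(\tfrac12,f\times g)\ge\exp\big((\sqrt2+o(1))\Phi(k)\big).
$$
\end{thm}

The conductor here has size $k^2$, so the constant agrees with that of Theorem \ref{thm1}(a). In both theorems it is essential that the two members of the pair come from the same family. Thus our discriminants are positive products of two primes. The proof does not cover negative or prime discriminants, nor the quadratic twists of a fixed modular form.

\section{Notation and review}

\subsection{Positive definite kernels}
A \emph{kernel} on a finite set $\F$ is a symmetric function $K:\F\times\F\to\R$. Products and functions of kernels, and the signs $\le$ and $\ge$, are always understood pointwise, and a real number is identified with the constant kernel. We write $K\succeq0$, and call $K$ positive definite, if the matrix $(K(f,g))$ has no negative eigenvalue. The notation $K\succeq K'$ means $K-K'\succeq0$. Put
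$$
\Sigma(K)=\sum_{f,g\in\F}K(f,g).
$$

A kernel of the form $x(f)x(g)$ is positive definite. So are sums, limits and, by Schur's theorem, products of positive definite kernels. Since $\Sigma(K)\ge0$ whenever $K\succeq0$, we have
\begin{equation}\label{2.1}
\Sigma(wK)\ge\Sigma(wK')\qquad\text{if }w\succeq0\text{ and }K\succeq K'.
\end{equation}
Also, if $K\succeq1$ and $K'\succeq1$ then $KK'\succeq K'\succeq1$.

\subsection{Gegenbauer polynomials}
Let $n\ge4$. Let $G_0=1,G_1,G_2,\ldots$ be the orthonormal polynomials, with positive leading coefficients, for the probability measure on $[-1,1]$ proportional to $(1-t^2)^{(n-3)/2}dt$. With $G_{-1}=0$ and $b_0=0$, they satisfy
\begin{equation}\label{2.2}
tG_m=b_{m+1}G_{m+1}+b_mG_{m-1},\qquad b_m=\Big(\frac{m(m+n-3)}{(2m+n-2)(2m+n-4)}\Big)^{\frac12}.
\end{equation}
By the addition theorem, $|G_m(t)|\le G_m(1)$ on $[-1,1]$, and $G_m(1)^2$ is the dimension of the space of spherical harmonics of degree $m$ on the unit sphere $S^{n-1}\subset\R^n$ (see \cite{DGS}). Comparing with the dimension of the space of polynomials of degree at most $M$ in $n$ variables gives
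\begin{equation}\label{2.3}
\sum_{m\le M}G_m(1)^2\le\binom{n+M}{M}.
\end{equation}

Let ${\mathcal C}_n$ be the set of linear combinations of the $G_m$ with non-negative coefficients. Schoenberg \cite{Sc} proved that a polynomial $F$ lies in ${\mathcal C}_n$ if and only if $F(\langle u,v\rangle)$ is positive definite on every finite subset of $S^{n-1}$. In particular, ${\mathcal C}_n$ is closed under multiplication.

\subsection{Dirichlet $L$-functions}
If $q\equiv q'\pmod4$ are distinct odd primes, then $qq'$ is a positive fundamental discriminant, and for $n\ge1$
\begin{equation}\label{2.4}
\chi_{qq'}(n)=\Big(\frac nq\Big)\Big(\frac n{q'}\Big).
\end{equation}

For a fundamental discriminant $d>1$, the function $\vartheta(y)=\sum_{n\ge1}\chi_d(n)e^{-\pi n^2y/d}$ satisfies $\vartheta(1/y)=\sqrt y\,\vartheta(y)$, and
$$
(d/\pi)^{\frac14}\Gamma(\tfrac14)L(\tfrac12,\chi_d)=\int_0^\infty\vartheta(y)y^{\frac14}\frac{dy}y.
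$$
Splitting the integral at $y=e^{2z}$ gives, for every real $z$,
\begin{equation}\label{2.5}
L(\tfrac12,\chi_d)=\sum_{n=1}^\infty\frac{\chi_d(n)}{\sqrt n}\Big(W\Big(\frac{ne^z}{\sqrt d}\Big)+W\Big(\frac{ne^{-z}}{\sqrt d}\Big)\Big),
\end{equation}
where
$$
W(x)=\frac1{\Gamma(\frac14)}\int_{\pi x^2}^\infty e^{-y}y^{\frac14}\frac{dy}y.
$$
For all $x>0$ we have
\begin{equation}\label{2.6}
0\le W(x)\le1,\qquad1-W(x)\ll x^{\frac14},\qquad W(x)\ll1/x.
\end{equation}
To count large values we shall use Heath-Brown's estimate \cite[Theorem 2]{HB}
\begin{equation}\label{2.7}
\sum_{1<d\le X}|L(\tfrac12,\chi_d)|^4\ll_\epsilon X^{1+\epsilon},
\end{equation}
the sum being over fundamental discriminants.

\subsection{Rankin--Selberg $L$-functions}
Let $\lambda_f(n)$ be the normalized Hecke eigenvalues of $f\in H_k$. By Deligne's theorem, $\lambda_f(p)=2\cos\theta_f(p)$ with $\theta_f(p)$ real. For $\operatorname{Re}s>1$,
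\begin{equation}\label{2.8}
L(s,f\times g)=\exp\Big(\sum_p\sum_{\nu\ge1}\frac{4\cos(\nu\theta_f(p))\cos(\nu\theta_g(p))}{\nu p^{\nu s}}\Big).
\end{equation}
If $f\ne g$, then $(2\pi)^{-2s}\Gamma(s)\Gamma(s+k-1)L(s,f\times g)$ is entire and invariant under $s\mapsto1-s$. Writing $a_n(f,g)$ for the Dirichlet coefficients in \eqref{2.8}, we therefore have (see \cite[Chapter 5]{IK})
\begin{equation}\label{2.9}
L(\tfrac12,f\times g)=2\sum_{n=1}^\infty\frac{a_n(f,g)}{\sqrt n}W_k(n),
\end{equation}
where
$$
W_k(n)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(s+\frac12)\Gamma(s+k-\frac12)}{\Gamma(\frac12)\Gamma(k-\frac12)}(4\pi^2n)^{-s}\frac{ds}s.
$$
The ratio of gamma functions is ${\mathbb E}(\xi^s)$, where $\xi$ is the product of two independent gamma variables with parameters $\frac12$ and $k-\frac12$. Hence $W_k(n)={\mathbb P}(\xi>4\pi^2n)$, and Markov's inequality for $\xi^{-1/4}$ and for $\xi$ gives
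\begin{equation}\label{2.10}
0\le W_k(n)\le1,\qquad1-W_k(n)\ll(n/k)^{\frac14},\qquad W_k(n)\ll k/n.
\end{equation}

Put $h_f=2\pi^2/((k-1)L(1,{\rm sym}^2f))$. Then $0<h_f\ll(\log k)/k$ by \cite{HL}. For large $k$ and $mn\le k^2/10^4$, Petersson's formula gives (see \cite[Lemma 2.1]{RS})
\begin{equation}\label{2.11}
\sum_{f\in H_k}h_f\lambda_f(m)\lambda_f(n)=\delta_{m,n}+O(e^{-k}).
\end{equation}

\section{Large values in a family of pairs}

Theorems \ref{thm1} and \ref{thm2} are both instances of a statement about kernels, Theorem \ref{thm3} below. In this section we formulate it and reduce it to two propositions.

Let $\F$ be a finite set, and suppose that for each prime power $p^\nu$ we are given a function $x_{p^\nu}:\F\to[-2,2]$. Define kernels $a_n$ on $\F$ by
\begin{equation}\label{3.1}
\sum_{n=1}^\infty\frac{a_n(f,g)}{n^s}=\exp\Big(\sum_p\sum_{\nu\ge1}\frac{x_{p^\nu}(f)x_{p^\nu}(g)}{\nu p^{\nu s}}\Big).
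\end{equation}
Comparison with $\zeta(s)^4$ shows that $|a_n|\le d_4(n)$.

Let $Q$ be large, and let $\omega$ and $V_1,V_2,\ldots$ be kernels with
\begin{equation}\label{3.2}
\omega\succeq0,\qquad\tfrac12\le\omega\le1,\qquad V_n\succeq0,
\end{equation}
and, with absolute implied constants,
\begin{equation}\label{3.3}
|V_n-\omega|\ll n^{\frac14}Q^{-\frac18},\qquad|V_n|\ll\min(1,Q/n).
\end{equation}
The kernel whose large values we seek is
$$
\LL=\sum_{n=1}^\infty\frac{a_nV_n}{\sqrt n}.
$$
This series converges absolutely, and
\begin{equation}\label{3.4}
|\LL|\ll_\epsilon Q^{\frac12+\epsilon}.
\end{equation}

Next we choose the primes that are to resonate. Fix $\delta>0$, and put
$$
N=Q^\delta,\qquad Z=\frac{\log N\log_2N}{\log_3N},\qquad\ell=\log_2Z.
$$
Throughout, $j$ runs over the integers with $\ell^2\le j\le\log Z$. Set
\begin{equation}\label{3.5}
B_j=\{p:\ Ze^{j/\ell}<p\le Ze^{(j+1)/\ell}\},\qquad\PP=\bigcup_jB_j,
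\end{equation}
so that every prime in $\PP$ has size $Z^{1+o(1)}=(\log Q)^{1+o(1)}$. Define the kernel
$$
P(f,g)=\sum_{p\in\PP}\frac{x_p(f)x_p(g)}{\sqrt p}.
$$
Our only assumption on the distribution of the $x_p(f)$ is that
\begin{equation}\label{3.6}
\Big|\sum_{p\in B_j}\frac{x_p(f)^2-1}{\sqrt p}\Big|\le Z^{\frac14}\qquad\text{for all }j\text{ and all }f\in\F.
\end{equation}
All terms $o(1)$ below tend to zero as $Q\to\infty$, uniformly in $\F$ and in the functions $x_{p^\nu}$.

\begin{thm}\label{thm3}
Let $\delta,\epsilon>0$ be fixed. Suppose that \eqref{3.2}, \eqref{3.3} and \eqref{3.6} hold, and that $|\F|\ge NQ^{\frac12+\epsilon}$. Then there is a kernel $w$ with $0\le w\le N^{1+o(1)}$ and $\Sigma(w)\ge|\F|^2$ such that
$$
\sum_{f\ne g}w(f,g)\LL(f,g)\ge\exp\big((2+o(1))\Phi(N)\big)\,\Sigma(w).
$$
In particular, $\LL(f,g)\ge\exp((2+o(1))\Phi(N))$ for some $f\ne g$.
\end{thm}

The kernel $w$ plays the role of the square of the resonator. Our first proposition constructs it, and the second replaces $\LL$ by a short Euler product.

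\begin{prop}\label{prop1}
If \eqref{3.6} holds, then there is a kernel $w$ with
\begin{equation}\label{3.7}
0\le w\le N^{1+o(1)},\qquad w\succeq1,
\end{equation}
such that, for every $\omega$ as in \eqref{3.2},
\begin{equation}\label{3.8}
\Sigma(\omega wP)\ge(2+o(1))\Phi(N)\,\Sigma(\omega w).
\end{equation}
\end{prop}

\begin{prop}\label{prop2}
If \eqref{3.2} and \eqref{3.3} hold, then for every kernel $w$ with $w\ge0$ and $w\succeq0$ we have
$$
\Sigma(w\LL)\ge\Sigma(\omega we^P)-O\big(Q^{-\frac19}\Sigma(w)\big).
$$
\end{prop}

The propositions are proved in Sections \ref{sec6} and \ref{sec7}. Granting them, Theorem \ref{thm3} follows quickly.

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $w$ from Proposition \ref{prop1}. Since $w\succeq1$, we have $w\succeq0$ and $\Sigma(w)\ge|\F|^2$. Since $\omega w\ge0$, Jensen's inequality and \eqref{3.8} give
$$
\Sigma(\omega we^P)\ge\Sigma(\omega w)\exp\Big(\frac{\Sigma(\omega wP)}{\Sigma(\omega w)}\Big)\ge\tfrac12\Sigma(w)\exp\big((2+o(1))\Phi(N)\big).
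$$
By Proposition \ref{prop2}, it follows that
$$
\Sigma(w\LL)\ge\exp\big((2+o(1))\Phi(N)\big)\,\Sigma(w).
$$
It remains to remove the terms $f=g$. By \eqref{3.4}, \eqref{3.7} and the lower bound on $|\F|$, they contribute
$$
\ll|\F|N^{1+o(1)}Q^{\frac12+\frac\epsilon2}=o(|\F|^2)=o(\Sigma(w)).
$$
This proves the first assertion, and the second follows because $w\ge0$.
\end{proof}

\section{Quadratic Dirichlet $L$-functions}

In this section we deduce Theorem \ref{thm1}. Let $\F$ be a set of primes in $[D,2D]$, all lying in one residue class modulo $4$, and put $x_{p^\nu}(q)=(\frac pq)^\nu$. By \eqref{2.4}, we have $a_n(q,q')=\chi_{qq'}(n)$ for $q\ne q'$. The primes in $\PP$ will be smaller than $D$, so the sum in \eqref{3.6} vanishes identically.

The usual weight $W(n/\sqrt{qq'})$ is not positive definite in $(q,q')$. The next lemma repairs this by a Gaussian smoothing.

\begin{lem}\label{lem1}
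There are kernels $\omega$ and $V_n$ on $\F$, satisfying \eqref{3.2} and \eqref{3.3} with $Q=D$, such that for all $q\ne q'$
$$
\omega(q,q')L(\tfrac12,\chi_{qq'})=2\LL(q,q').
$$
\end{lem}

\begin{proof}
Put $\phi_v(q)=\exp(-(\log q-v)^2)$, and define
\begin{align*}
\omega(q,q')&=\sqrt{\frac2\pi}\int_\R\phi_v(q)\phi_v(q')\,dv,\\
V_n(q,q')&=\sqrt{\frac2\pi}\int_\R W(ne^{-v})\phi_v(q)\phi_v(q')\,dv.
\end{align*}
These kernels are positive definite, because $W\ge0$. With $v=\log\sqrt{qq'}-z$ we have
$$
(\log q-v)^2+(\log q'-v)^2=\tfrac12\log^2(q/q')+2z^2.
$$
Therefore $\omega(q,q')=\exp(-\frac12\log^2(q/q'))$, which lies in $[\frac12,1]$, and
\begin{equation}\label{4.1}
V_n(q,q')=\omega(q,q')\sqrt{\frac2\pi}\int_\R W\Big(\frac{ne^z}{\sqrt{qq'}}\Big)e^{-2z^2}dz.
\end{equation}
The measure $\sqrt{2/\pi}\,e^{-2z^2}dz$ is an even probability measure. So \eqref{2.6} gives $0\le V_n\le1$, $|V_n-\omega|\ll(n/D)^{1/4}$ and $V_n\ll D/n$, and these imply \eqref{3.3}. Integrating \eqref{2.5} against the same measure and comparing with \eqref{4.1} gives the stated identity.
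\end{proof}

\subsection{Arbitrary sets of primes}
For part (b), let $\F$ consist of those of the given primes that lie in the more popular class modulo $4$. Let $0<\delta'<\delta$. Apply Theorem \ref{thm3} with the weights of Lemma \ref{lem1} and with $N=D^{\delta'}$. Since $\Phi(N)\sim\sqrt{\delta'}\,\Phi(D)$ and $\omega\le1$, we find $q\ne q'$ in $\F$ with
$$
L(\tfrac12,\chi_{qq'})\ge\exp\big((2\sqrt{\delta'}+o(1))\Phi(D)\big).
$$
Letting $\delta'$ tend to $\delta$ proves part (b).

To obtain \eqref{1.2}, put $D=\sqrt X$ and take the primes in $[D,D+\frac13D^{2\theta-1}]$. The product of any two of them lies in $[X,X+X^\theta]$. By \cite{BHP}, an interval $[x,x+x^{0.525}]$ with $x$ large contains $\gg x^{0.525}/\log x$ primes. As $2\theta-1>0.525$, we have $\gg D^{2\theta-1}/\log D$ primes, and part (b) applies with any $\delta<2\theta-\frac32$. Since $\Phi(X)\sim\sqrt2\,\Phi(D)$, this gives \eqref{1.2}.

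\subsection{Counting large values}
For part (a), put $D=\sqrt X$, and let $\F$ be the set of primes $q\equiv1\pmod4$ in $(D,\sqrt2D]$. Then $|\F|\gg D/\log D$, and $X<qq'\le2X$ for $q,q'\in\F$. Fix $\delta$ with $c^2/2<\delta<\frac12$, and take $N=D^\delta$. Theorem \ref{thm3} and Lemma \ref{lem1} give
$$
\sum_{q\ne q'}w(q,q')\omega(q,q')L(\tfrac12,\chi_{qq'})\ge\exp\big((\sqrt{2\delta}+o(1))\Phi(X)\big)\,\Sigma(w).
$$

Let ${\mathcal S}$ be the set of discriminants $d=qq'$ with $L(\frac12,\chi_d)\ge\exp(c\Phi(X))$. The pairs with $qq'\notin{\mathcal S}$ contribute at most $\exp(c\Phi(X))\Sigma(w)$, and $c<\sqrt{2\delta}$. So the remaining pairs contribute at least $\Sigma(w)\ge|\F|^2=X^{1-o(1)}$. Each $d$ arises from two ordered pairs, and $w\le X^{\delta/2+o(1)}$. By H\"older's inequality and \eqref{2.7},
$$
X^{1-o(1)}\le X^{\frac\delta2+o(1)}\sum_{d\in{\mathcal S}}L(\tfrac12,\chi_d)\le X^{\frac\delta2+\frac14+o(1)}|{\mathcal S}|^{\frac34}.
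$$
Thus $|{\mathcal S}|\ge X^{1-2\delta/3-o(1)}$. Part (a) follows on taking $\delta$ close to $c^2/2$.

\subsection{Bounded height}
For part (c) we keep the last choice of $D$ and $\F$, but use a much shorter sum. Fix $0<\eta<1$ with $\sqrt{2(1-\eta)}>c$, and put
$$
Q=D^\eta,\qquad N=D^{1-\eta},\qquad Y=Q^{\frac34},\qquad A=\tfrac14\log Q.
$$
Then $|\F|\ge NQ^{3/4}$. Let $\xi$ be a centred normal variable of variance $2A$, so that ${\mathbb E}(e^{s\xi})=e^{As^2}$. Take $\omega=1$, and let $V_n$ be the constant kernel
$$
V_n={\mathbb P}\big(|\log n+\xi|\le\log Y\big)=\frac1{2\pi i}\int_{(1)}n^{-s}\,\frac{Y^s-Y^{-s}}s\,e^{As^2}ds.
$$
Markov's inequality gives
$$
V_n\le(Y/n)e^A=Q/n,\qquad1-V_n\le2(n/Y)^{\frac14}e^{A/16}\le2n^{\frac14}Q^{-\frac18}.
$$
So \eqref{3.2} and \eqref{3.3} hold, and Theorem \ref{thm3} provides $q\ne q'$ with
$$
\LL(q,q')\ge\exp\big((\sqrt{2(1-\eta)}+o(1))\Phi(X)\big).
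$$

On the other hand, summing over $n$ and moving the line of integration to $\operatorname{Re}s=0$, we find
$$
\LL(q,q')=\frac1\pi\int_\R L(\tfrac12+it,\chi_{qq'})\frac{\sin(t\log Y)}te^{-At^2}dt.
$$
Put $T=3/\sqrt\eta$, so that $e^{-AT^2}=X^{-9/8}$. Since $L(\frac12+it,\chi_{qq'})\ll X^{1/2}(1+|t|)$, the range $|t|>T$ contributes $o(1)$. The range $|t|\le T$ contributes
$$
\ll(\log X)\max_{|t|\le T}|L(\tfrac12+it,\chi_{qq'})|.
$$
This completes the proof of Theorem \ref{thm1}.

\section{Rankin--Selberg $L$-functions}

We now deduce Theorem \ref{thm2}. Take $Q=k$, fix $0<\delta<\frac12$, and put $x_{p^\nu}(f)=2\cos(\nu\theta_f(p))$. Let $\omega=1$, and let $V_n$ be the constant kernel $W_k(n)$. Conditions \eqref{3.2} and \eqref{3.3} follow from \eqref{2.10}. By \eqref{2.8} and \eqref{2.9}, we have $L(\frac12,f\times g)=2\LL(f,g)$ for $f\ne g$.

Let $\F$ be the set of $f\in H_k$ that satisfy the inequality in \eqref{3.6} for every $j$. Since $x_p(f)^2-1=\lambda_f(p^2)$, and the primes in $\PP$ have size $(\log k)^{1+o(1)}$, formula \eqref{2.11} gives
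$$
\sum_{f\in H_k}h_f\Big(\sum_{p\in B_j}\frac{x_p(f)^2-1}{\sqrt p}\Big)^2=\sum_{p\in B_j}\frac1p+o(1)\ll1.
$$
There are at most $\log Z$ values of $j$, so Chebyshev's inequality shows that
$$
\sum_{f\notin\F}h_f\ll Z^{-\frac12}\log Z=o(1).
$$
The sum of all the $h_f$ is $1+o(1)$, and each is $\ll(\log k)/k$. Hence $|\F|\gg k/\log k$.

Theorem \ref{thm3} therefore applies, and gives $f\ne g$ with
$$
L(\tfrac12,f\times g)\ge\exp\big((2\sqrt\delta+o(1))\Phi(k)\big).
$$
Letting $\delta$ tend to $\frac12$ proves Theorem \ref{thm2}.

\section{Proof of Proposition \ref{prop1}}\label{sec6}

We begin with a single sphere. The following lemma is an explicit version of the polynomial used in \cite{KL} and \cite{BN}.

\begin{lem}\label{lem2}
Let $n\ge M\ge4$ be integers. There are a polynomial $R\in{\mathcal C}_n$ and a number
$$
\tau=2\sqrt{\frac Mn}\Big(1+O\Big(\frac Mn+\frac1{\sqrt M}\Big)\Big)
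$$
such that $(t-\tau)R(t)$ and $R(t)^2-1$ both lie in ${\mathcal C}_n$, and $R(t)^2\le\binom{n+M}M$ for $|t|\le1$.
\end{lem}

\begin{proof}
Let $h=\lfloor\sqrt M\rfloor$ and $I=\{M-h+1,\ldots,M\}$. Put
$$
r_m=\kappa\sin\Big(\frac{\pi(M+1-m)}{h+1}\Big)\qquad(m\in I),
$$
and $r_m=0$ for $m\notin I$, where $\kappa>0$ is chosen so that $\sum r_m^2=1$. Then $R=\sum r_mG_m$ lies in ${\mathcal C}_n$. The bound for $R(t)^2$ follows from the Cauchy--Schwarz inequality and \eqref{2.3}. The polynomial $R^2$ also lies in ${\mathcal C}_n$, and by orthonormality its coefficient of $G_0$ is $\sum r_m^2=1$. Hence $R^2-1\in{\mathcal C}_n$.

Now put $b=\min_{m\in I}b_m$ and $\tau=2b\cos(\pi/(h+1))$. By \eqref{2.2}, we have $b_m=\sqrt{m/n}\,(1+O(m/n))$ for $m\in I$, so $\tau$ has the stated size. The coefficient of $G_m$ in $tR(t)$ is $b_mr_{m-1}+b_{m+1}r_{m+1}$. If $m\notin I$, this is at least $0=\tau r_m$. If $m\in I$, it is at least
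$$
b(r_{m-1}+r_{m+1})=2b\cos\Big(\frac\pi{h+1}\Big)r_m=\tau r_m.
$$
Here we used that $r_{M+1}=0$, and that the sine vanishes at $m=M-h$ and at $m=M+1$. Thus $(t-\tau)R(t)\in{\mathcal C}_n$.
\end{proof}

We apply the lemma once for each block $B_j$. Write $u_j=j/\ell$, so that $\ell\le u_j\le(\log Z)/\ell$, and put
$$
n_j=|B_j|,\qquad\rho_j=\sum_{p\in B_j}\frac1{\sqrt p},\qquad M_j=\Big\lfloor\frac Z{\ell u_j^2\log Z}\Big\rfloor.
$$
The prime number theorem with its classical error term gives, uniformly in $j$,
\begin{equation}\label{6.1}
n_j\sim\frac{Ze^{u_j}}{\ell\log Z},\qquad\rho_j\sim\frac{\sqrt Z\,e^{u_j/2}}{\ell\log Z}.
\end{equation}
Also $M_j\to\infty$ and $n_j/M_j\sim u_j^2e^{u_j}\to\infty$, again uniformly. Let $R_j$ and $\tau_j$ be given by Lemma \ref{lem2} with $n=n_j$ and $M=M_j$. Then $\tau_j\sim2e^{-u_j/2}/u_j$. Since $\sum_j1/j\sim\ell$, we obtain
\begin{equation}\label{6.2}
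\sum_j\rho_j\tau_j\sim\frac{2\sqrt Z}{\log Z}\sum_j\frac1j\sim\frac{2\sqrt Z\log_2Z}{\log Z}\sim2\Phi(N).
\end{equation}
Similarly,
$$
\log\binom{n_j+M_j}{M_j}\le M_j\log\frac{e(n_j+M_j)}{M_j}\sim M_ju_j\sim\frac Z{j\log Z},
$$
and therefore
\begin{equation}\label{6.3}
\sum_j\log\binom{n_j+M_j}{M_j}\le(1+o(1))\frac{Z\log_2Z}{\log Z}=(1+o(1))\log N.
\end{equation}

For $f\in\F$, put $\rho_j(f)=\sum_{p\in B_j}x_p(f)^2/\sqrt p$. By \eqref{3.6} we have $|\rho_j(f)-\rho_j|\le Z^{1/4}$, so $\rho_j(f)>0$ by \eqref{6.1}. We may thus form the unit vectors
$$
v_j(f)=\frac1{\sqrt{\rho_j(f)}}\big(x_p(f)p^{-\frac14}\big)_{p\in B_j}\in S^{n_j-1},
$$
and the kernels $t_j(f,g)=\langle v_j(f),v_j(g)\rangle$. With this notation,
$$
P(f,g)=\sum_j\sqrt{\rho_j(f)\rho_j(g)}\;t_j(f,g).
$$
Each square root is within $Z^{1/4}$ of $\rho_j$, and $|t_j|\le1$. Hence
\begin{equation}\label{6.4}
\Big|P-\sum_j\rho_jt_j\Big|\le Z^{\frac14}\log Z=o(\Phi(N)).
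\end{equation}

We now define
$$
w=\prod_jR_j(t_j)^2.
$$
Lemma \ref{lem2} and \eqref{6.3} give $0\le w\le N^{1+o(1)}$. By Lemma \ref{lem2} and Schoenberg's theorem, each factor $R_j(t_j)^2$ is $\succeq1$, and so $w\succeq1$. This proves \eqref{3.7}.

For each $j$, the kernel
$$
\omega\,(t_j-\tau_j)\,w=\omega\cdot\big((t_j-\tau_j)R_j(t_j)\big)\cdot R_j(t_j)\cdot\prod_{i\ne j}R_i(t_i)^2
$$
is a product of positive definite kernels. The sum of its entries is therefore non-negative; that is,
$$
\Sigma(\omega wt_j)\ge\tau_j\Sigma(\omega w).
$$
Multiply by $\rho_j$ and sum over $j$. Since $\omega w\ge0$, the estimates \eqref{6.2} and \eqref{6.4} yield \eqref{3.8}, and Proposition \ref{prop1} is proved.

\section{Proof of Proposition \ref{prop2}}\label{sec7}

Define kernels $e_n$ by
$$
\sum_{n=1}^\infty\frac{e_n(f,g)}{n^s}=\exp\Big(\sum_{p\in\PP}\frac{x_p(f)x_p(g)}{p^s}\Big).
$$
As $\PP$ is finite, this series converges absolutely for every $s$, and its value at $s=\frac12$ is $e^P$. It is known that the coefficients of Rankin--Selberg $L$-functions form positive definite kernels (see \cite{LP}). We need a slight refinement, which has the same proof.

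\begin{lem}\label{lem3}
For all $n\ge1$ we have $a_n\succeq e_n$.
\end{lem}

\begin{proof}
Delete from the exponent in \eqref{3.1} the terms with $\nu=1$ and $p\in\PP$, and let $e_n'$ be the coefficients of the resulting Dirichlet series. Each $e_n$ and each $e_n'$ is a polynomial, with non-negative coefficients, in the positive definite kernels $x_{p^\nu}(f)x_{p^\nu}(g)$. So $e_n\succeq0$ and $e_n'\succeq0$. Since $e_1'=1$,
$$
a_n-e_n=\sum_{\substack{m\mid n\\ m<n}}e_me'_{n/m}\succeq0. \qedhere
$$
\end{proof}

As $V_n\succeq0$ and $w\succeq0$, Lemma \ref{lem3} and \eqref{2.1} give
\begin{equation}\label{7.1}
\Sigma(w\LL)\ge\Sigma\Big(w\sum_{n=1}^\infty\frac{e_nV_n}{\sqrt n}\Big).
\end{equation}
It remains to replace $V_n$ by $\omega$. The $|e_n|$ are bounded by the Dirichlet coefficients of $\exp(4\sum_{p\in\PP}p^{-s})$. So \eqref{3.3} gives, pointwise,
$$
\Big|\sum_{n=1}^\infty\frac{e_nV_n}{\sqrt n}-\omega e^P\Big|\ll Q^{-\frac18}\sum_{n=1}^\infty\frac{|e_n|}{n^{1/4}}\le Q^{-\frac18}\exp\Big(4\sum_{p\in\PP}p^{-\frac14}\Big).
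$$
The last sum over primes is at most $(\log Q)^{3/4+o(1)}$, so the right side is $\ll Q^{-1/9}$. Inserting this into \eqref{7.1}, and using $w\ge0$, proves Proposition \ref{prop2}.

\begin{thebibliography}{99}

\bibitem{Ai} C. Aistleitner, \emph{Lower bounds for the maximum of the Riemann zeta function along vertical lines}, Math. Ann. 365 (2016), 473--496.

\bibitem{AMM} C. Aistleitner, K. Mahatab and M. Munsch, \emph{Extreme values of the Riemann zeta function on the $1$-line}, Int. Math. Res. Not. (2019), 6924--6932.

\bibitem{BHP} R. C. Baker, G. Harman and J. Pintz, \emph{The difference between consecutive primes, II}, Proc. London Math. Soc. 83 (2001), 532--562.

\bibitem{BN} A. Barg and D. Nogin, \emph{Spectral approach to linear programming bounds on codes}, Probl. Inf. Transm. 42 (2006), 77--89.

\bibitem{BS} A. Bondarenko and K. Seip, \emph{Large greatest common divisor sums and extreme values of the Riemann zeta function}, Duke Math. J. 166 (2017), 1685--1701.

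\bibitem{BT} R. de la Bret\`eche and G. Tenenbaum, \emph{Sommes de G\'al et applications}, Proc. London Math. Soc. 119 (2019), 104--134.

\bibitem{DKMS} P. Darbar, B. Kerr, M. Munsch and I. Shparlinski, \emph{Large values of $L(\sigma,\chi)$ over ratio sets of thin sets of characters}, arXiv:2604.02960.

\bibitem{DM} P. Darbar and G. Maiti, \emph{Large values of quadratic Dirichlet $L$-functions}, Math. Ann. 392 (2025), 4573--4605.

\bibitem{DGS} P. Delsarte, J. M. Goethals and J. J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata 6 (1977), 363--388.

\bibitem{DW1} Z. Dong, W. Wang, H. Zhang and S. Zhao, \emph{Extreme values of quadratic Dirichlet $L$-functions}, arXiv:2607.20408.

\bibitem{DW2} Z. Dong, W. Wang, H. Zhang and S. Zhao, \emph{Large values of quadratic Dirichlet $L$-functions at bounded height}, arXiv:2611.38706.

\bibitem{FGH} D. W. Farmer, S. M. Gonek and C. P. Hughes, \emph{The maximum size of $L$-functions}, J. Reine Angew. Math. 609 (2007), 215--236.

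\bibitem{GS} A. Granville and K. Soundararajan, \emph{The distribution of values of $L(1,\chi_d)$}, Geom. Funct. Anal. 13 (2003), 992--1028.

\bibitem{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995), 235--275.

\bibitem{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. 140 (1994), 161--181.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{KL} G. A. Kabatiansky and V. I. Levenshtein, \emph{Bounds for packings on a sphere and in space}, Problemy Peredachi Informatsii 14 (1978), 3--25.

\bibitem{La} Y. Lamzouri, \emph{A note on large values of Dirichlet $L$-functions for characters of fixed order at $1/2<\sigma\le1$}, arXiv:2606.09818.

\bibitem{LP} J. D. Lichtman and A. Pascadi, \emph{Density theorems for ${\rm GL}_n$ via Rankin--Selberg $L$-functions}, preprint, 2024.

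\bibitem{NS} M. Navon and A. Samorodnitsky, \emph{Linear programming bounds for codes via a covering argument}, Discrete Comput. Geom. 41 (2009), 199--207.

\bibitem{OA} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026.

\bibitem{RS} Z. Rudnick and K. Soundararajan, \emph{Lower bounds for moments of $L$-functions: symplectic and orthogonal examples}, Proc. Sympos. Pure Math. 75 (2006), 293--303.

\bibitem{Sc} I. J. Schoenberg, \emph{Positive definite functions on spheres}, Duke Math. J. 9 (1942), 96--108.

\bibitem{So} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. 342 (2008), 467--486.

\end{thebibliography}

\end{document}
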